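\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{On the numbers and heights of characters\\ of $p$-constrained groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{de}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\bl}{bl}
\newcommand{\F}{\mathbb F}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a normal $p$-subgroup of a finite group $G$, and let $\chi$ be an irreducible character of $G$ lying over $\mu\in\Irr(U)$. The relative defect $d_U(\chi)$ is given by $p^{d_U(\chi)}=|G:U|_p\,\mu(1)/\chi(1)_p$, and $\chi$ is called $U$-projective if $d_U(\chi)=0$. We prove:

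Theorem: If $C_G(U)\le U$, then $\sum_{\chi\in\Irr(G)}p^{-2d_U(\chi)}\le |U|$.

In particular $G$ has at most $|U|$ irreducible characters which are $U$-projective. This settles Robinson's conjecture on such characters of $p$-constrained groups, a non-coprime form of the $k(GV)$-problem. Applications to heights of characters and to the blocks of linear groups are given.
\end{abstract}

\section{Introduction}
Throughout the paper $p$ is a prime, and groups other than algebraic groups are finite.

Let $U$ be a normal $p$-subgroup of a group $G$. If $\chi\in\Irr(G)$ lies over $\mu\in\Irr(U)$, then $\chi(1)/\mu(1)$ divides $|G:U|$, and the \emph{relative defect} $d_U(\chi)\ge0$ is defined by
\[p^{d_U(\chi)}=\frac{|G:U|_p}{(\chi(1)/\mu(1))_p}.\]
The characters of relative defect zero are called \emph{$U$-projective}. We write $k_0(G,U)$ for their number, and $k(G)=|\Irr(G)|$. We are concerned with the case $C_G(U)\le U$. The groups with such a subgroup $U$ are exactly the $p$-constrained groups with $O_{p'}(G)=1$. For them we prove the following inequality.

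\begin{main}
Let $U$ be a normal $p$-subgroup of a group $G$ with $C_G(U)\le U$, and let $\rho$ be the proportion of $p$-regular elements in $G/U$. Then
\[\sum_{\chi\in\Irr(G)}p^{-2d_U(\chi)}\le\rho\,|U|.\]
The inequality is strict if $U$ is non-abelian.
\end{main}

\begin{cor}\label{C1}
With the same hypotheses, let $P$ be a Sylow $p$-subgroup of $G$. Then:

(a) $k_0(G,U)\le|U|$;

(b) $\sum_{\chi\in\Irr(G)}\chi(1)_p^2\le|P|\,|P:Z(U)|$.

\noindent Both inequalities are strict unless $U=P$ and $P$ is abelian.
\end{cor}

These questions come from Brauer's $k(B)$-problem. Nagao \cite{Nag} reduced its $p$-soluble case to the inequality $k(HV)\le|V|$ for a $p'$-group $H$ acting faithfully on an $\F_p$-space $V$. This is the $k(GV)$-theorem, whose proof was completed by Gluck, Magaard, Riese and Schmid \cite{GMRS}. The inequality can fail when $p$ divides $|H|$, as $S_4$ shows.

Robinson \cite{R} then proposed a conjecture on the numbers and heights of characters of $p$-constrained groups. For elementary abelian $U$ it asks for the bound $k_0(G,U)\le|U|$, and it is this bound that we call Robinson's conjecture here. Corollary~\ref{C1} establishes it for arbitrary $U$, together with a bound involving the heights of all irreducible characters.

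Robinson's conjecture was a motivation for the non-coprime $k(GV)$-problem. Guralnick and Tiep \cite{GT} bounded $k(HV)$ for almost quasi-simple groups $H$, outside a list of exceptions. Further families were treated by Keller \cite{Ke} and by Guralnick and Mar\'oti \cite{GM}. The recent class number bounds of Yan \cite{Y} for constrained groups assume $p$-solubility. The Main Theorem places no restriction on $G/U$, and it is sharp also when $p$ divides $|G:U|$ (Example~\ref{E1}). It does not, however, give Brauer's bound $k(G)\le|P|$ for every such group.

Our proof follows an approach of Kn\"orr \cite{Kn}, who introduced the generalized character $\delta(h)=|V:C_V(h)|$ in the coprime case. Gow \cite{Gow} and Robinson and Thompson \cite{RT} used generalized characters of absolute value $\sqrt\delta$, under self-duality assumptions on the module. In Section~\ref{Stheta} we allow coefficients in $\mathbb Z[e^{2\pi i/p}]$ and obtain such a function on the $p$-regular elements of the whole group $\GL(V)$. It is a product of Gauss sums, of the kind which occurs in Kondo's formula \cite{Ko}. Neither the $k(GV)$-theorem nor the classification of the finite simple groups is used. Section~\ref{Sapp} contains applications to blocks.

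\section{Preliminaries}
For a group $G$, let $G^\circ$ be the set of its $p$-regular elements, and let $g_{p'}$ be the $p'$-part of $g\in G$. The inner product of class functions is written $[\ ,\ ]$. The set of irreducible characters of $G$ lying over a character $\mu$ of a normal subgroup is $\Irr(G|\mu)$. We put $\zeta=e^{2\pi i/p}$. Congruences modulo $1-\zeta$ are taken in the ring of all algebraic integers. A rational integer is divisible by $1-\zeta$ in this ring only if it is divisible by $p$.

\begin{lem}\label{Lmean}
Let $a_1,\dots,a_r$ be non-zero algebraic integers in a cyclotomic field, and let $c_1,\dots,c_r$ be positive rational numbers. If $c=\sum_ic_i|a_i|^2$ is rational, then $\sum_ic_i\le c$.
\end{lem}
\noindent\textbf{Proof.} Every automorphism $\sigma$ of the field commutes with complex conjugation, so $c=\sum_ic_i|a_i^\sigma|^2$. For each $i$ the product $\prod_\sigma|a_i^\sigma|^2$ is a positive integer. Hence the arithmetic mean of the numbers $|a_i^\sigma|^2$ is at least $1$. Averaging over $\sigma$ gives the result.\qed

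\begin{lem}\label{LBr} \emph{\cite[Lemma 2.15 and Theorem 3.19]{Nav}} Let $G$ be a group.

(a) The function equal to $|G|_p$ on $G^\circ$ and to $0$ elsewhere is a generalized character of $G$.

(b) If $\chi,\psi\in\Irr(G)$ lie in different $p$-blocks, then $\sum_{s\in G^\circ}\chi(s)\overline{\psi(s)}=0$.
\end{lem}

\begin{lem}\label{Lcop}
Let $s$ be an automorphism of $p'$-order of a $p$-group $U$, and let $V=U/\Phi(U)$.

(a) If $s$ acts trivially on $V$, then $s=1$.

(b) $|V:C_V(s)|\cdot|\{\mu\in\Irr(U)\mid\mu^s=\mu\}|\le|U|$. This is strict if $s=1$ and $U$ is non-abelian.
\end{lem}
\noindent\textbf{Proof.} Part (a) is a theorem of Burnside. By the Glauberman correspondence \cite[Theorem 13.1]{Is}, the number of characters fixed by $s$ is
\[k(C_U(s))\le|C_U(s)|\le|\Phi(U)|\,|C_V(s)|.\]
This gives (b).\qed

\begin{lem}\label{LCl}
Let $\pi$ be a set of primes. Let $K$ be a normal $\pi$-subgroup and $N$ a central $\pi'$-subgroup of a group $T$, and let $\mu\in\Irr(K)$ be $T$-invariant. Then there exist a group $\Gamma$, a central $\pi$-subgroup $Z$ of $\Gamma$ with $\Gamma/Z=T/K$, a character $\eta\in\Irr(Z)$ and a bijection $\chi\mapsto\chi^*$ from $\Irr(T|\mu)$ onto $\Irr(\Gamma|\eta)$ such that:

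(a) $\chi(1)=\mu(1)\chi^*(1)$;

(b) $NK/K$ lifts to a central subgroup of $\Gamma$, which we identify with $N$, and $\chi$ and $\chi^*$ lie over the same character of $N$.
\end{lem}
\noindent\textbf{Proof.} We use Clifford's theory of projective representations (see \cite[Chapter 11]{Is}). Take a projective representation $\mathcal P$ of $T/N$ associated with $\mu$, and regard it as one of $T$. Its factor set $\alpha$ is defined on $T/KN$.

After rescaling, $\mathcal P$ has determinant $1$ on a set of coset representatives for $KN$ containing $1$. Then every $\det\mathcal P(t)$ is a root of unity of $\pi$-order. Take determinants in $\mathcal P(x)\mathcal P(y)=\alpha(x,y)\mathcal P(xy)$. Since $\mu(1)$ is a $\pi$-number, we see that the values of $\alpha$ generate a finite $\pi$-subgroup $Z$ of $\mathbb C^*$.

Let $\Gamma$ be the set $Z\times T/K$ with multiplication
\[(z,x)(z',y)=(zz'\alpha(x,y)^{-1},xy),\]
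and let $\eta(z)=z$. The irreducible representations of $\Gamma$ over $\eta$ are the maps $(z,x)\mapsto z\mathcal Q(x)$, where $\mathcal Q$ is an irreducible projective representation of $T/K$ with factor set $\alpha^{-1}$. By Clifford's theorem, $\mathcal Q\mapsto\mathcal P\otimes\mathcal Q$ gives the required bijection, and (a) holds. Part (b) follows because $\mathcal P(n)=1$ and $\alpha(x,n)=\alpha(n,x)=1$ for $n\in N$.\qed

\bigskip
We also need two facts about general linear groups, for which our reference is \cite{DL}. Let $\mathbf G=\GL_n(\overline\F_p)$ with its standard Frobenius map $F$, so that $\mathbf G^F=\GL_n(p)$. We consider pairs $(\mathbf T,\vartheta)$, where $\mathbf T$ is an $F$-stable maximal torus and $\vartheta\in\Irr(\mathbf T^F)$. Let $R_{\mathbf T}^\vartheta$ be the corresponding Deligne--Lusztig character, and let $\varepsilon_{\mathbf T}=(-1)^r$, where $r$ is the $\F_p$-rank of $\mathbf T$.

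Two pairs are \emph{geometrically conjugate} if, for some $m$, they become conjugate under $\mathbf G^{F^m}$ when their characters are composed with the norm maps
\[\mathbf T^{F^m}\to\mathbf T^F,\qquad t\mapsto tF(t)\cdots F^{m-1}(t).\]
The same then holds for every multiple of $m$. In the next lemma the sums run over $\mathbf G^F$-conjugacy classes of pairs.

\begin{lem}\label{LDL}
(a) Let $f$ be a class function on $\mathbf G^F$ with $f(g)=f(g_{p'})$ for all $g$. Then
\[f=\sum_{(\mathbf T,\vartheta)}[f_{\mathbf T^F},\vartheta]\,\frac{R_{\mathbf T}^\vartheta}{[R_{\mathbf T}^\vartheta,R_{\mathbf T}^\vartheta]}.\]

(b) For each geometric conjugacy class $\mathcal C$, the function
\[\chi_{\mathcal C}=(-1)^n\sum_{(\mathbf T,\vartheta)\in\mathcal C}\varepsilon_{\mathbf T}\,\frac{R_{\mathbf T}^\vartheta}{[R_{\mathbf T}^\vartheta,R_{\mathbf T}^\vartheta]}\]
is an irreducible character of $\mathbf G^F$.
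\end{lem}
\noindent\textbf{Proof.} Put $W(\mathbf T)=N_{\mathbf G}(\mathbf T)/\mathbf T$. By \cite[(7.14.1)]{DL} the trivial character equals $\sum_{\mathbf T}R^1_{\mathbf T}/|W(\mathbf T)^F|$, summed over the classes of tori. Multiply this identity by $f$. The character formula \cite[Theorem 4.2]{DL} gives
\[f\cdot R^1_{\mathbf T}=\sum_{\vartheta\in\Irr(\mathbf T^F)}[f_{\mathbf T^F},\vartheta]R_{\mathbf T}^\vartheta.\]
Moreover $[R_{\mathbf T}^\vartheta,R_{\mathbf T}^\vartheta]$ is the order of the stabilizer of $\vartheta$ in $W(\mathbf T)^F$, by \cite[Theorem 6.8]{DL}. This proves (a). Part (b) is \cite[Theorem 10.7(i)]{DL}, which applies because $\mathbf G$ has connected centre.\qed

\section{Properties of the function $\theta$}\label{Stheta}
Let $E_e$ be the subfield of $\overline\F_p$ with $p^e$ elements and let $\Tr_e$ be its trace to $\F_p$. For $e\mid m$, let $\mathrm N_{m/e}$ be the norm from $E_m$ to $E_e$.

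Choose generators $\gamma_e$ of the groups $E_e^*$ such that $\mathrm N_{m/e}(\gamma_m)=\gamma_e$ whenever $e\mid m$. This can be done along the chain of fields $E_{j!}$, because every generator lifts to a generator under a surjection of finite cyclic groups. The other $\gamma_e$ are then obtained as norms. Fix also an injective homomorphism $\tau:\overline\F_p^{\,*}\to\mathbb C^*$, and set
\[\langle a,\gamma_e^j\rangle_e=\tau(a)^j\qquad(a\in E_e^*,\ j\in\mathbb Z).\]
This is a symmetric non-degenerate pairing on $E_e^*$, and
\begin{equation}\label{eqnorm}
\langle a,x\rangle_m=\langle a,\mathrm N_{m/e}(x)\rangle_e\qquad(e\mid m,\ a\in E_e^*,\ x\in E_m^*).
\end{equation}

For $a\in E_e^*$ consider the Gauss sum
\[g_e(a)=-\sum_{x\in E_e^*}\langle a,x\rangle_e\,\zeta^{\Tr_e(x)}.\]
Clearly $g_e(1)=1$ and $g_e(a^p)=g_e(a)$. If $a\ne1$, then $|g_e(a)|^2=p^e$ by \cite[Theorem 5.11]{LN}, and
\[g_e(a)\equiv-\sum_{x\in E_e^*}\langle a,x\rangle_e=0\pmod{1-\zeta}.\]
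By (\ref{eqnorm}), the Davenport--Hasse theorem \cite[Theorem 5.14]{LN} takes the form
\begin{equation}\label{eqDH}
g_m(a)=g_e(a)^{m/e}\qquad(e\mid m,\ a\in E_e^*).
\end{equation}

\begin{de}
Let $V$ be a finite $\F_p$-space and let $h\in\GL(V)$. Write the characteristic polynomial of $h$ as a product $f_1\cdots f_t$ of monic irreducible polynomials over $\F_p$, and let $a_i$ be a root of $f_i$. We put
\[\theta(h)=\prod_{i=1}^tg_{\deg f_i}(a_i),\qquad\delta(h)=|V:C_V(h)|.\]
The same symbols denote the resulting class functions on any group which acts linearly on $V$.
\end{de}

\begin{lem}\label{Lth} Let $h\in\GL(V)$. Then:

(a) $\theta(1)=1$ and $\theta(h)=\theta(h_{p'})$;

(b) $|\theta(h)|^2=\delta(h_{p'})$;

(c) if $h_{p'}\ne1$, then $\theta(h)\equiv0\pmod{1-\zeta}$.
\end{lem}
\noindent\textbf{Proof.} The elements $h$ and $h_{p'}$ have the same characteristic polynomial, and $h_{p'}$ is semisimple. So the codimension of $C_V(h_{p'})$ is the sum of the degrees of those $f_i$ with $a_i\ne1$. All assertions now follow from the properties of $g_e$ listed above.\qed

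\begin{prop}\label{Pint}
The function $\theta$ is a $\mathbb Z[\zeta]$-linear combination of irreducible characters of $\GL(V)$.
\end{prop}
\noindent\textbf{Proof.} Identify $\GL(V)$ with $\mathbf G^F$, and let $\mathbf T$ be an $F$-stable maximal torus. Then $\mathbf T^F=E_{e_1}^*\times\dots\times E_{e_r}^*$, acting by multiplication on $V=E_{e_1}\oplus\dots\oplus E_{e_r}$, and $\varepsilon_{\mathbf T}=(-1)^r$. Every irreducible character of $\mathbf T^F$ has the form
\[\vartheta_x(s)=\prod_i\langle s_i,x_i\rangle_{e_i}\]
for a unique $x=(x_1,\dots,x_r)\in\mathbf T^F$.

By (\ref{eqDH}) we have $\theta(s)=\prod_ig_{e_i}(s_i)$ for all $s\in\mathbf T^F$. Expanding this product, we obtain
\begin{equation}\label{eqtor}
[\theta_{\mathbf T^F},\vartheta_x]=\varepsilon_{\mathbf T}\,\zeta^{\tr x},
\end{equation}
where $\tr x=\sum_i\Tr_{e_i}(x_i)$ is the trace of $x$ on $V$.

We claim that $\tr x$ depends only on the geometric conjugacy class of $(\mathbf T,\vartheta_x)$. Let $m$ be a multiple of all the $e_i$. Use as coordinates on $\mathbf T$ its $n$ weights on $V\otimes\overline\F_p$, so that $\mathbf T^{F^m}=(E_m^*)^n$.

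Consider the $i$-th factor and write $e=e_i$. Its coordinates can be numbered $t_j$, $j\in\mathbb Z/e\mathbb Z$, in such a way that $F(t)_j=t_{j+1}^p$ and $t_0$ identifies the fixed points of $F$ with $E_e^*$. The $i$-th component of the norm of $t\in\mathbf T^{F^m}$ is then $\prod_{j=0}^{e-1}\mathrm N_{m/e}(t_j)^{p^j}$. By (\ref{eqnorm}) and the symmetry of the pairings, its pairing with $x_i$ equals
\[\prod_{j=0}^{e-1}\langle t_j,x_i^{p^j}\rangle_m.\]
Thus the composite of $\vartheta_x$ with the norm map restricts to the $n$ coordinate subgroups as the characters $\langle\,\cdot\,,y\rangle_m$, where $y$ runs over the eigenvalues of $x$ with their multiplicities. A conjugation carrying one maximal torus to another only permutes the coordinates. Hence geometrically conjugate pairs give the same multiset of eigenvalues, which proves the claim.

Write $\tr\mathcal C$ for the common value of $\tr x$ on a class $\mathcal C$. Lemma~\ref{Lth}(a), Lemma~\ref{LDL} and (\ref{eqtor}) now yield
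\[\theta=(-1)^n\sum_{\mathcal C}\zeta^{\tr\mathcal C}\,\chi_{\mathcal C},\]
as required.\qed

\begin{rem}
For $\GL_2(2)\cong S_3$, the function $\theta$ takes the values $1,1,-2$ on the elements of orders $1,2,3$. It is the irreducible character of degree $2$ minus the sign character.
\end{rem}

\section{Proof of the Main Theorem}
We first bound the contribution of a single inertia group, presented as a central extension. Then we add these contributions over the orbits of $G$ on $\Irr(U)$. A central $p'$-subgroup is carried along for use in Section~\ref{Sapp}.

\subsection*{Central extensions}
\begin{prop}\label{Pkey}
Let a group $\Gamma$ act linearly on a finite $\F_p$-space $V$. Assume that the $p$-regular elements acting trivially form a central subgroup $N$, and let $Z$ be a central $p$-subgroup of $\Gamma$. Let $\eta\in\Irr(Z)$ and $\lambda\in\Irr(N)$. Let $\xi$ be a character of $\Gamma$ of $p'$-degree with $\xi_N=\xi(1)\lambda$. Then
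\[\sum_{\psi\in\Irr(\Gamma|\eta\times\lambda)}\left(\frac{\psi(1)_p}{|\Gamma:Z|_p}\right)^2\le\frac1{|\Gamma:Z|}\sum_{s\in\Gamma^\circ}\delta(s)|\xi(s)|^2.\]
\end{prop}
\noindent\textbf{Proof.} Let $\Theta$ be the class function equal to $\theta\xi$ on $\Gamma^\circ$ and to $0$ elsewhere. For $\psi\in\Irr(\Gamma|\eta\times\lambda)$ put
\[m_\psi=[\Theta,\psi],\qquad a_\psi=\frac{|\Gamma|_p}{\psi(1)_p}\,m_\psi.\]
These numbers lie in a cyclotomic field. We claim that $a_\psi$ is a non-zero algebraic integer.

By Proposition~\ref{Pint} and Lemma~\ref{LBr}(a), the function $|\Gamma|_p\Theta$ is a $\mathbb Z[\zeta]$-linear combination of characters. So $|\Gamma|_p\,m_\psi$ is an algebraic integer. On the other hand, let $s$ run over representatives of the $p$-regular classes of $\Gamma$. Then
\begin{equation}\label{eqcen}
\frac{|\Gamma|}{\psi(1)}\,m_\psi=\sum_s\theta(s)\xi(s)\,\frac{|\Gamma:C_\Gamma(s)|\,\overline{\psi(s)}}{\psi(1)}.
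\end{equation}
The fractions on the right are values of a central character, so (\ref{eqcen}) is an algebraic integer as well. The greatest common divisor of $|\Gamma|_p$ and $|\Gamma|/\psi(1)$ is $|\Gamma|_p/\psi(1)_p$. Therefore $a_\psi$ is an algebraic integer.

Each $s\in N$ contributes $\xi(1)$ to (\ref{eqcen}). Every other term is divisible by $1-\zeta$, by Lemma~\ref{Lth}(c). Hence (\ref{eqcen}) is congruent to the $p'$-number $|N|\xi(1)$ modulo $1-\zeta$. In particular $m_\psi\ne0$, and the claim follows.

Next we compute $\sum_\psi|m_\psi|^2$. As $\Theta(ng)=\lambda(n)\Theta(g)$ for $n\in N$ and $g\in\Gamma$, all constituents of $\Theta$ lie over $\lambda$. The projection of $\Theta$ on the span of $\Irr(\Gamma|\eta)$ is the function
\[g\mapsto\frac1{|Z|}\sum_{z\in Z}\overline{\eta(z)}\,\Theta(zg).\]
The sets $z\Gamma^\circ$, $z\in Z$, are pairwise disjoint. So this projection takes the value $\eta(z)\Theta(s)/|Z|$ at $zs$, for $z\in Z$ and $s\in\Gamma^\circ$, and it vanishes elsewhere. By Lemma~\ref{Lth}(b),
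\[\sum_\psi|m_\psi|^2=\frac1{|Z|\,|\Gamma|}\sum_{s\in\Gamma^\circ}\delta(s)|\xi(s)|^2.\]
Multiplying by $|Z|^2$, we get
\[\sum_\psi\left(\frac{\psi(1)_p}{|\Gamma:Z|_p}\right)^2|a_\psi|^2=\frac1{|\Gamma:Z|}\sum_{s\in\Gamma^\circ}\delta(s)|\xi(s)|^2.\]
The right side is rational. Indeed, a Galois automorphism replaces $\xi(s)$ by $\xi(s^j)$ for some $j$ prime to $|\Gamma|$, and $\delta(s^j)=\delta(s)$. Now Lemma~\ref{Lmean} completes the proof.\qed

\subsection*{The general case}
\begin{thm}\label{Tgen}
Let $U$ be a normal $p$-subgroup and $N$ a central $p'$-subgroup of a group $G$, with $C_G(U)\le UN$. Put $H=G/U$, regard $N$ as a subgroup of $H$, and let $\lambda\in\Irr(N)$. Then there exists $\xi\in\Irr(H|\lambda)$ of $p'$-degree, and for every such $\xi$,
\[\sum_{\chi\in\Irr(G|\lambda)}p^{-2d_U(\chi)}\le\frac{|U|}{|H|}\sum_{s\in H^\circ}|\xi(s)|^2\le|U|.\]
The first inequality is strict if $U$ is non-abelian.
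\end{thm}
\noindent\textbf{Proof.} Let $Q$ be a Sylow $p$-subgroup of $H$. The character of $H$ induced from $1_Q\times\lambda$ has $p'$-degree, so one of its irreducible constituents can be taken as $\xi$. The second inequality holds because $[\xi,\xi]=1$.

The group $H$ acts on $V=U/\Phi(U)$ and on $\Irr(U)$. Every element of $H^\circ$ has a $p$-regular preimage in $G$. By Lemma~\ref{Lcop}(a) and the hypothesis, the elements of $H^\circ$ acting trivially on $V$ are therefore exactly those of $N$.

Let $\mu\in\Irr(U)$, let $T$ be its inertia group in $G$, and put $H_\mu=T/U$. Apply Lemma~\ref{LCl} with $K=U$ and $\pi=\{p\}$ to obtain $\Gamma$, $Z$ and $\eta$. Together with the Clifford correspondence, it gives a bijection $\chi\mapsto\psi$ from $\Irr(G|\mu\times\lambda)$ onto $\Irr(\Gamma|\eta\times\lambda)$ with $\chi(1)=|H:H_\mu|\,\mu(1)\,\psi(1)$. Thus
\[p^{-d_U(\chi)}=\frac{\psi(1)_p}{|\Gamma:Z|_p}.\]

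The group $\Gamma$ acts on $V$ through $H_\mu$, and the restriction of $\xi$ to $H_\mu$ may be viewed as a character of $\Gamma$. Since $Z$ is a central $p$-subgroup, $\Gamma^\circ$ maps bijectively onto $H_\mu^\circ$. Proposition~\ref{Pkey} now gives
\[\sum_{\chi\in\Irr(G|\mu\times\lambda)}p^{-2d_U(\chi)}\le\frac1{|H_\mu|}\sum_{s\in H_\mu^\circ}\delta(s)|\xi(s)|^2.\]

We add these inequalities over representatives of the $H$-orbits on $\Irr(U)$. This is the same as adding them over all $\mu$ with weights $|H_\mu|/|H|$. Hence
\[\sum_{\chi\in\Irr(G|\lambda)}p^{-2d_U(\chi)}\le\frac1{|H|}\sum_{s\in H^\circ}|\xi(s)|^2\,\delta(s)\,|\{\mu\in\Irr(U)\mid\mu^s=\mu\}|.\]
The first inequality, and its strictness for non-abelian $U$, follow from Lemma~\ref{Lcop}(b).\qed

\medskip
Taking $N=1$ and $\xi=1_H$ in Theorem~\ref{Tgen}, we obtain the Main Theorem.

\medskip
\noindent\textbf{Proof of Corollary~\ref{C1}.} Each $U$-projective character contributes $1$ to the sum in the Main Theorem, which gives (a). If $\chi$ lies over $\mu\in\Irr(U)$, then $\chi(1)_p=|P:U|\,\mu(1)\,p^{-d_U(\chi)}$ and $\mu(1)^2\le|U:Z(U)|$. Hence
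\[\sum_\chi\chi(1)_p^2\le|P:U|^2\,|U:Z(U)|\sum_\chi p^{-2d_U(\chi)}\le|P|\,|P:Z(U)|.\]
Equality in (a) or (b) forces $\sum_\chi p^{-2d_U(\chi)}=|U|$. Then $U$ is abelian and $\rho=1$, so that $U=P$.\qed

\section{An application: blocks}\label{Sapp}
We first remove the assumption $O_{p'}(G)=1$ from the bound on heights. Recall that $G$ is \emph{$p$-constrained} if $O_p(G/O_{p'}(G))$ contains its centralizer in $G/O_{p'}(G)$. If $\chi$ lies in a block of maximal defect, its height $h(\chi)$ is given by $p^{h(\chi)}=\chi(1)_p$.

\begin{cor}\label{Cbl}
Let $G$ be a $p$-constrained group and let $B$ be a $p$-block of $G$ whose defect group $P$ is a Sylow $p$-subgroup. Put $U=P\cap O_{p',p}(G)$. Then
\[\sum_{\chi\in\Irr(B)}p^{2h(\chi)}\le|P|\,|P:Z(U)|.\]
\end{cor}
\noindent\textbf{Proof.} Let $K=O_{p'}(G)$. All characters in $B$ lie over one $G$-orbit on $\Irr(K)$. Choose $\nu$ in this orbit and let $T$ be its inertia group. Since $B$ contains a character of $p'$-degree, $|G:T|$ is prime to $p$. In particular $O_{p',p}(G)\le T$.

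Apply Lemma~\ref{LCl} to $T$, $K$ and $\nu$, with $\pi=p'$ and $N=1$. We obtain a group $\Gamma$ with a central $p'$-subgroup $Z$, and an injection of $\Irr(B)$ into $\Irr(\Gamma|\eta)$ which preserves the $p$-parts of the degrees. The preimage of $O_{p',p}(G)/K$ in $\Gamma$ is $U^*\times Z$, where $U^*\cong U$. Moreover $C_\Gamma(U^*)\le U^*Z$, because $G$ is $p$-constrained. Theorem~\ref{Tgen} therefore applies to $\Gamma$, $U^*$, $Z$ and $\eta$. Since $|\Gamma|_p=|P|$, the computation in the proof of Corollary~\ref{C1}(b) gives the result.\qed

\medskip
For linear groups, characters of defect zero can be replaced by arbitrary blocks. Let $\bl(X)$ be the number of $p$-blocks of a group $X$. If $X$ is a $p'$-group, then $\bl(X)=k(X)$. So the next result is a second extension of the $k(GV)$-theorem to non-coprime actions.

\begin{thm}\label{Tbl}
Let $V$ be a finite $\F_p$-space, let $H\le\GL(V)$, and let $v_1,\dots,v_r$ represent the $H$-orbits on $V$. Then
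\[\sum_{i=1}^r\bl(C_H(v_i))\le|V|.\]
The inequality is strict if $p$ divides $|H|$.
\end{thm}
\noindent\textbf{Proof.} Let $I$ be any subgroup of $\GL(V)$. By Proposition~\ref{Pint} we may write $\theta_I=\sum_{\chi\in\Irr(I)}c_\chi\chi$ with $c_\chi\in\mathbb Z[\zeta]$. The proof of Proposition~\ref{Pkey}, with $\Gamma=I$, $Z=N=1$ and $\xi=1_I$, shows that
\[\sum_{s\in I^\circ}\theta(s)\overline{\psi(s)}\ne0\qquad\mbox{for every }\psi\in\Irr(I).\]
By Lemma~\ref{LBr}(b), each block of $I$ then contains a character $\chi$ with $c_\chi\ne0$. Lemmas~\ref{Lmean} and \ref{Lth}(b) give
\[\bl(I)\le\sum_\chi|c_\chi|^2=\frac1{|I|}\sum_{h\in I}\delta(h_{p'}).\]
Adding over the groups $I=C_H(v_i)$, we get
\[\sum_{i=1}^r\bl(C_H(v_i))\le\frac1{|H|}\sum_{h\in H}|V:C_V(h_{p'})|\,|C_V(h)|.\]
As $C_V(h)\le C_V(h_{p'})$, each summand on the right is at most $|V|$. It is smaller than $|V|$ when $h$ is a non-trivial $p$-element.\qed

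\begin{ex}\label{E1}
Equality holds in the Main Theorem in each of the following cases.

(i) $G=E_e\rtimes E_e^*$ and $U=E_e$. Here $\rho=1$, and $G$ has $|U|$ irreducible characters, all of them $U$-projective. So Corollary~\ref{C1} is sharp too.

(ii) $G=S_4$, $p=2$ and $U=O_2(G)$. The degrees are $1,1,2,3,3$, so the left side is $4\cdot\frac14+1=2$. Also $\rho=\frac12$ and $|U|=4$.

(iii) $G$ is any $p$-group and $U$ is a maximal abelian normal subgroup. The left side is $\sum_\chi\chi(1)^2/|G:U|^2=|U|/|G:U|$, and $\rho=1/|G:U|$.

Both sides of the inequality are multiplicative, so direct products of these groups give further examples.
\end{ex}

\begin{ex}
In Corollary~\ref{C1}(b) the subgroup $Z(U)$ cannot be replaced by $U$. Let $G=\SL_2(3)$, $p=2$ and $U=P=Q_8$. The degrees are $1,1,1,2,2,2,3$. Hence $\sum_\chi\chi(1)_2^2=16$, whereas $|P|\,|P:U|=8$.
\end{ex}

\end{document}
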